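\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\epsilon}\newcommand{\md}{\mathsf d}
\newcommand{\dist}{\operatorname{dist}}\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Lip}{\operatorname{Lip}}\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Optimal mixing rates for singular hyperbolic flows]{Optimal mixing rates and a sharp smoothness threshold for singular hyperbolic flows}
\author{Claude}
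\date{Autonomous unpublished manuscript}

\begin{abstract}
Singular hyperbolic attractors with two-dimensional center-unstable subspaces are known to mix superpolynomially for an open and dense set of flows.

We show that an equilibrium in the attractor forces this rate for every $C^r$ flow, $r>1$, apart from an explicit degenerate case. For no finite $r$ can the rate be improved. In dimension three we locate the smoothness at which exponential mixing sets in. It is $r_*=1+\chi^u/|\chi^s|$, where $\chi^u,\chi^s$ are the nonzero Lyapunov exponents of the SRB measure. Above $r_*$, mixing is exponential. Below $r_*$, a generic small time change of any $C^2$ attractor, including the classical Lorenz attractor, is not exponentially mixing.
\end{abstract}
\maketitle

\section{Introduction}

An attractor of a flow can be robustly transitive and still contain an equilibrium. In dimension three such attractors are singular hyperbolic~\cite{MPP} and carry a unique SRB measure~\cite{APPV}. For Lorenz attractors with a smooth stable foliation, correlations decay superpolynomially~\cite{AMV} and in fact exponentially~\cite{AM16}.

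Ara\'ujo \& Melbourne~\cite{AM} dispensed with smoothness of the foliation for attractors of codimension two, meaning $\dim E^{cu}=2$. They prove superpolynomial mixing for a $C^2$-open and $C^\infty$-dense set of flows \cite[Theorem~9.5]{AM}. For an individual flow with an equilibrium they prove mixing \cite[Theorem~9.7]{AM}, and they leave the rate open \cite[Remark~9.8]{AM}. Li \& Liu~\cite{LL} have since obtained open and dense superpolynomial mixing for equilibrium states; see also the preprint~\cite{Ar} on denseness of exponential mixing. Here we ask which rate holds with no perturbation of the flow.

\subsubsection*{Main results}
We consider codimension two attractors that contain an equilibrium and are \emph{nondegenerate} (Definition~\ref{def:nd}). It is enough that one unstable separatrix converges neither to a periodic orbit nor to an equilibrium. The condition also holds for locally eventually onto Lorenz attractors, and under the hypotheses of \cite[Theorem~9.7]{AM}. We prove the following for the SRB measure of a $C^r$ vector field.

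\begin{itemize}
\item[(A)] For every $r>1$ and in every dimension, correlations decay superpolynomially (Theorem~\ref{thm:rapid}).
\item[(B)] This is optimal for every finite $r$. Any prescribed superpolynomial rate fails for some nondegenerate $C^r$ attractor, in a dimension depending on $r$ (Theorem~\ref{thm:Ck}).
\item[(C)] In dimension three, the threshold for exponential mixing is
\[
r_*=1+\chi^u/|\chi^s| .
\]
For a $C^2$ flow we have $1<r_*<2$. If $r>r_*$, all small $C^r$ time changes mix exponentially. If $r<r_*$, a generic one violates any prescribed superpolynomial rate (Corollary~\ref{cor:sharp}).
\end{itemize}

The positive half of (C) holds in every dimension and is not restricted to time changes: mixing is exponential whenever $\min\{r,2\}>r_*$ (Theorem~\ref{thm:exp}). Since it costs little, we prove this and (A) for equilibrium states of hyperbolic H\"older potentials.

We do not treat degenerate attractors, the endpoint $r=r_*$, or $\dim E^{cu}>2$. Nor do we determine the threshold when $r_*\ge2$.

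\subsubsection*{Example}
The classical Lorenz attractor is locally eventually onto~\cite{Tu,LMP}. Its Lyapunov dimension is $r_*+1$, numerically about $2.06$. So the exponential mixing of~\cite{AM16} survives small time changes of smoothness above approximately $1.06$, and is generically destroyed below that value.

\subsubsection*{Methods and earlier work}
The logarithmic singularity of the roof function was used to prove mixing in~\cite{LMP}. A quantitative form of that idea, combined with Dolgopyat's approach to rapid mixing~\cite{Db}, gives (A). For $r>r_*$ the stable holonomies satisfy Lipschitz estimates at typical points, and the equilibrium supplies a matching lower bound. We then run the cancellation scheme of~\cite{Da}. As in Tsujii \& Zhang~\cite{TZ}, the scale depends on the point and cancellation is only required at good times. The negative results make the roof function almost lattice valued, the mechanism behind the examples of Ruelle~\cite{Ru} and Pollicott~\cite{Po}. The correction is applied after a time delay, which makes it small in $C^r$.

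Sections~\ref{sec:SH} and~\ref{sec:ind} set up the Poincar\'e map and an inducing scheme. Sections~\ref{sec:hol} and~\ref{sec:nonint} contain the upper and lower bounds on holonomies. Rates of mixing are proved in Section~\ref{sec:mix}, and their optimality in Section~\ref{sec:opt}.

\subsubsection*{Notation}
The positive constants $c,C$ may change from line to line, and $a\asymp b$ means $c\le a/b\le C$. A subscript $n$ on a function denotes a Birkhoff sum. We write
\[
\rho_{v,w}(t)=\int v\;w\circ Z_t\,d\mu-\int v\,d\mu\int w\,d\mu .
\]
An observable $v$ is \emph{smooth along the flow} if each derivative of $t\mapsto v(Z_tz)$ exists and is bounded uniformly in $z$. For $C^\infty$ flows this includes all $C^\infty$ observables.

\section{Singular hyperbolic attractors and Poincar\'e maps}\label{sec:SH}

Let $G$ be a $C^r$ vector field, $r>1$, on a compact Riemannian manifold $M$, with flow $Z_t$. Set $\alpha=\min\{r-1,1\}$. Throughout, $\Lambda$ is a codimension two singular hyperbolic attractor. Thus $\Lambda$ is a nontrivial transitive attracting set with hyperbolic equilibria and a dominated splitting $E^s\oplus E^{cu}$, where $E^s$ is uniformly contracted, $\dim E^{cu}=2$, and area in $E^{cu}$ is uniformly expanded.

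We use the following facts from \cite[Sections~2 and~6]{AM}. At an equilibrium, the eigenvalues along $E^{cu}$ satisfy $-\lambda^u<\lambda^s<0<\lambda^u$. A trapping neighborhood carries an invariant H\"older foliation by uniformly contracted $C^r$ stable leaves. We write $z\sim z'$ for points on the same leaf. Holonomies between transversals $S,S'$ are absolutely continuous, with Jacobian given by the usual formula
\begin{equation}\label{eq:jac}
\lim_{t\to\infty}|\det DZ_t|T_zS|\,/\,|\det DZ_t|T_{z'}S'| .
\end{equation}

\begin{defn}
A \emph{model} for $\Lambda$ consists of the following.

(M1) A finite union $X$ of smooth cross-sections, foliated by the traces of weak stable leaves. The projection $\pi$ along leaves maps $X$ onto a union $\bar X$ of smooth transversal curves, which we identify with intervals. The relation $Z_{s(y)}y\sim\pi y$ defines a H\"older function $s$ on $X$ vanishing on $\bar X$.

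(M2) A finite union $I\subset\bar X$ of compact intervals, and a finite set $\cD$ with $\partial I\subset\cD\subset I$. Over each component of $I\setminus\cD$ there is a $C^r$ return time $\tau\ge c$ such that $f=Z_\tau$ maps leaves into leaves over $I$, away from $\partial X$. The quotient map $\bar f$ is transitive on $I$, and $|(\bar f^n)'|\ge c\lambda^n$ with $\lambda>1$.

(M3) At each end of each component, either $\tau$ extends across the boundary leaf as a $C^r$ return time, or that leaf lies in the stable manifold of an equilibrium. In the second case the end is called \emph{singular}, and nearby $f$ is a finite composition of regular transitions and one or more passages near equilibria.
\end{defn}

Models are provided by \cite[Sections~3, 4 and~7]{AM}. One takes for $I$ the support of an ergodic absolutely continuous measure of the quotient map. This support has interior \cite[Proposition~8.1]{AM}, so it is a finite union of intervals by the argument for Lemma~\ref{lem:cover}(a) below.

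A \emph{$u$-curve} is a $C^r$ curve in $X$ whose angle with the leaves exceeds a fixed small constant. By domination we can choose the constant so that all forward images of pieces of $\bar X$ are $u$-curves. We parametrize a $u$-curve $\gamma$ by $x=\pi\gamma(x)$. By~\eqref{eq:jac} its speed is $\asymp1$. Set $d(x)=\dist(x,\cD)$ and
\[
\psi_t(x)=|DZ_t\dot\gamma(x)\wedge G|\,/\,|G|^2,
\]
where $G$ is evaluated at $Z_t\gamma(x)$. This is the expansion of Liao's scaled linear Poincar\'e flow. At the $n$th return, $\psi_t\asymp|(\bar f^n)'|$.

\begin{lemma}\label{lem:pass}
At a small distance $u$ from a singular end, $\tau\asymp\log(1/u)$ and $|\bar f'|=(A+o(1))u^{\beta-1}$ for some $A>0$, $\beta\in(0,1)$. Along $u$-curves, $-d\tau/du\asymp1/u$. Everywhere, $|d\tau/dx|\le C/d(x)$, and $\psi_t(x)\le C/d(x)$ for $0\le t\le\tau$.
\end{lemma}

\begin{proof}
The assertions are preserved under composition, so consider one passage near an equilibrium $\sigma$. Its quotient map is $u\mapsto u^{-\lambda^s/\lambda^u}$ up to $C^{1+\eps}$ changes of coordinates \cite[proof of Lemma~8.4]{AM}.

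During the passage, $\int\|DG-DG(\sigma)\|\,dt\le C$. Since $\dot\gamma$ is uniformly transverse to the stable manifold of $\sigma$, we get $|DZ_t\dot\gamma|\asymp e^{\lambda^ut}$, and the distance to that manifold is $\asymp ue^{\lambda^ut}$. Hence $e^{\lambda^u\tau}\asymp1/u$ and $|G|\ge cue^{\lambda^ut}$, which bounds $\psi_t$. Orient $\gamma$ by increasing $u$. At the exit, $DZ_\tau\dot\gamma$ has length $\asymp1/u$, and its direction tends to that of $G$ as $u\to0$. Since $DZ_\tau\dot\gamma+(d\tau/du)G$ is tangent to the section, $-d\tau/du\asymp1/u$.
\end{proof}

We leave $\bar f$ undefined on $\cD$. However, it acts on all one-sided \emph{germs} $x^\pm$ of $I$. Singular ends are singular germs, and their images under $\bar f^n$, $n\ge1$, are called \emph{postsingular}. Let $\cZ_n$ be the set of open intervals of continuity of $\bar f^n$, and let $\Gamma$ be the subshift whose $n$-cylinders correspond to $\cZ_n$.

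\begin{lemma}\label{lem:cover}
(a) For every open interval $J\subset I$, the set $\bigcup_{n\ge0}\bar f^nJ$ omits only finitely many points of $I$.

(b) Every orbit in $\Lambda$ that converges to an equilibrium in neither time direction is traced by at least one, and by boundedly many, bi-infinite orbits of $\Gamma$.
\end{lemma}

\begin{proof}
(a) The union is open and dense. A component that misses $\cD$ maps into a single component, and by expansion it eventually reaches one of the finitely many components meeting $\cD$. Each of these has finitely many successors. All components descend from that of $J$, so there are finitely many.

(b) A forward dense orbit of $\Lambda$ enters $\pi^{-1}I$ and is coded from then on. Take limits of shifts of its itinerary. Each return time stays bounded in the limit, since otherwise the limit orbit would converge to an equilibrium.

Two codings of one orbit that use the same crossing of $X$ and the same germ agree from then on. Consecutive returns are separated by boundedly many crossings of $X$. This bounds the number of codings.
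\end{proof}

\begin{defn}\label{def:nd}
The attractor is \emph{nondegenerate} if, in some model, there are infinitely many germs $\xi$ with the following property: for some $n\ge0$, the germ $\bar f^n\xi$ is postsingular and none of $\xi,\dots,\bar f^{n-1}\xi$ is singular.
\end{defn}

\begin{prop}
The attractor is nondegenerate in each of these cases:
\begin{itemize}
\item[(i)] Some unstable separatrix in $\Lambda$ converges neither to a periodic orbit nor to an equilibrium. This holds if $G$ is Kupka--Smale and $\Lambda$ contains an equilibrium.
\item[(ii)] $\Lambda$ is a geometric Lorenz attractor whose map on $[-1,1]$ is locally eventually onto: some iterate of each open interval contains $(0,1)$.
\item[(iii)] The hypotheses of \cite[Theorem~9.7]{AM} hold.
\end{itemize}
\end{prop}

\begin{proof}
In case (i), the coded dense orbit accumulates on the separatrix, which therefore issues from a singular germ. The orbit of this germ is infinite. In case (ii), some postsingular germ is based in $[0,1)$, where all points have dense preimages. In case (iii), a postsingular point is by hypothesis an iterate of a point in the base of a full branch induced map, so it has infinitely many preimages.
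\end{proof}

\section{An inducing scheme with exponential tails}\label{sec:ind}

From now on, $\mu$ is an ergodic equilibrium state on $\Lambda$ for a H\"older potential $\phi$ that is \emph{hyperbolic}: $\sup_m\int\phi\,dm<P(\phi)$, the supremum being over invariant probability measures. (See~\cite{Le,PYY} for existence and uniqueness.) The choice $\phi=0$ gives measures of maximal entropy. The SRB measure corresponds to minus the infinitesimal rate of area expansion in $E^{cu}$, which has pressure zero by Ruelle's inequality and Pesin's formula.

The measure $\mu$ has positive entropy. Its exponents in $E^{cu}$ are $0$ and $\chi^u>0$. Let $\chi^s<0$ be its largest exponent in $E^s$. We normalize $P(\phi)=0$ and extend $\phi$ to $M$. Define
\[
\bar\tau=\tau+s\circ f,\qquad
\bar\phi(x)=\lim_{T\to\infty}\Big(\int_0^{T+\bar\tau(x)}\phi(Z_tx)\,dt-\int_0^T\phi(Z_t\bar fx)\,dt\Big),
\]
and use the same bar for any Lipschitz function in place of $\phi$. For $y\in\pi^{-1}x$ we have $\bar\phi_n(x)=\int_0^{\tau_n(y)}\phi(Z_ty)\,dt+O(1)$. So hyperbolicity of $\phi$ gives
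\begin{equation}\label{eq:neg}
\bar\phi_n\le C-c\bar\tau_n\le C-cn .
\end{equation}
By Gronwall's inequality and the form of the quotient map at a passage, these barred functions and $\log|\bar f'|$ have H\"older constant at most $Cd(x)^{-C}$ within distance $d(x)/2$ of $x$, for some fixed exponent.

Fix $\kappa>0$ small, and let $K$ be a large integer. A branch of $\bar f^{-n}$ on an interval is \emph{good} if, for $1\le k\le n$,
\begin{equation}\label{eq:good}
d\ge\tfrac12e^{-\kappa\max\{k,K\}}\quad\text{on the $k$th preimage of that interval.}
\end{equation}
Compositions of good branches are good. Since $k$th preimages are contracted by $C\lambda^{-k}$ and $\kappa$ is small, Birkhoff sums of the functions above along good branches have uniformly bounded H\"older seminorms.

\begin{prop}\label{prop:ind}
There are an open interval $Y\subset I$ and an at most countable family $\cA$ of good branches $a:Y\to I_a\subset Y$, with disjoint images, such that the following hold. Here $F=a^{-1}$ on $I_a$, and $R$ is the sum of $\bar\tau$ along the branch.

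(a) Every good branch from $Y$ into $Y$ is a word in $\cA$, and $R\ge1$.

(b) The induced potential has pressure zero. Its Gibbs measure $\nu$ on $\cA^\N$ satisfies $\int e^{\eps R}\,d\nu<\infty$ for some $\eps>0$.

(c) The suspension by $R$ of the natural extension of $\nu$ factors onto $(Z_t,\mu)$. A point with future $x$ and height $u$ is sent to the stable leaf of $Z_ux$, at bounded distance from $Z_ux$.
\end{prop}

\begin{proof}
\emph{Step 1: pressure.} For $E\subset I$ let $S_n(E)=\sum_{J\in\cZ_n}\sup_{J\cap E}e^{\bar\phi_n}$. By Lemma~\ref{lem:cover}(b) and Abramov's formula, $h(m)+\int\bar\phi\,dm\le0$ for ergodic measures $m$ on $\Gamma$. Moreover $\mu$ lifts to an ergodic $\bar\mu$ for which equality holds. The function $\bar\phi:\Gamma\to[-\infty,\infty)$ is continuous. The variational principle for upper semicontinuous potentials~\cite{Ke} then gives $S_n(I)\le C_\eps e^{\eps n}$ for all $\eps>0$.

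\emph{Step 2: short intervals.} We claim that $S_m(B)\le Ce^{-cm}$ for intervals $B$ with $|B|\le2e^{-\kappa m}$. Take $\eps_1\ll\eps_2\ll\kappa$ and $j=\lfloor\eps_1m\rfloor$. By~\eqref{eq:neg}, points with $\bar\tau_j\ge\eps_2m$ contribute at most $Ce^{Cj-c\eps_2m}$ to $S_j(B)$.

Let $x$ be any other point of $B$. By Lemma~\ref{lem:pass} and concavity of $u^\beta$, for $i\le j$ the piece of $\bar f^iB$ following $x$ has length at most $Ce^{C\bar\tau_i(x)}|B|$, which tends to $0$ as $m\to\infty$. For fixed $N$ and large $m$, such a piece meets at most two elements of $\cZ_N$. So these points contribute at most $C2^{j/N}e^{-cj}$. Taking $N$ large and using Step~1 for the remaining $m-j$ iterates proves the claim.

\emph{Step 3: hyperbolic times} (cf.~\cite{ABV}). Call $n$ a hyperbolic time for $x$ if $d(\bar f^{n-k}x)\ge e^{-\kappa\max\{k,K\}}$ for $1\le k\le n$. Let $E_n$ be the set of points for which at most half of the times in $[1,n]$ are hyperbolic.

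Each nonhyperbolic time up to $n-K$ lies in a block $(i,i+m]\subset(0,n]$ with $m\ge K$ and $d(\bar f^ix)<e^{-\kappa m}$. For $x\in E_n$ and $n$ large, some disjoint family of blocks has total length at least $n/5$. There are at most $e^{\delta_Kn}$ such families, where $\delta_K\to0$ as $K\to\infty$. Apply Step~2 to the blocks and Step~1 to the gaps. Choosing $\eps$ small and then $K$ large,
\begin{equation}\label{eq:tail}
S_n(E_n)\le(CC_\eps)^{n/K+1}e^{(\delta_K+\eps-c/5)n}\le Ce^{-c'n}.
\end{equation}
By the Shannon--McMillan--Breiman theorem, $\bar\mu(E_n)\to0$. Hence, in the natural extension, time $0$ is hyperbolic for the whole past with probability at least $\frac12$.

\emph{Step 4: inducing.} Take $q$ large. At a hyperbolic time $n$, the element of $\cZ_q$ containing $\bar f^nx$ pulls back by a good branch. Form a graph with vertex set $\cZ_q$. Its edges are the good branches on these intervals that are not compositions of shorter ones. Since cylinders are nested or disjoint, every good branch factors uniquely into edges.

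An edge of length $n$ has no hyperbolic time before $n$, so by~\eqref{eq:tail} the edges of length $n$ have total weight $O(e^{-cn})$. There are at most $e^{Cn}$ of them. H\"older's inequality and~\eqref{eq:neg} give $\sum_{\rm edges}\sup e^{\bar\phi_n+\eps\bar\tau_n}<\infty$ for small $\eps$. By Step~1, the edge shift has pressure at most $0$.

Induce the natural extension of $\bar\mu$ on the set where all branches ending at time $0$ are good. This gives an ergodic measure of free energy $0$ on an irreducible component of the edge shift. For a summable H\"older potential with the moment just obtained, on a finitely irreducible shift, the Gibbs measure is the only equilibrium state \cite[Theorem~2.2.9]{MU}. So the induced measure is Gibbs.

Finally, take first returns to one vertex $Y$ of the component. The number of edges in a return has exponential tails, so the exponential moment persists. As $\bar\mu$ has no atoms and $q$ is large, we can choose $Y$ without short returns, and then $R\ge1$.
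\end{proof}

For a word $w$, write $I_w=w(Y)$, $[w]$ for its cylinder, and $R_w(x)=R_{|w|}(wx)$. We identify sequences with the points they code. Fix $\theta<1$ close to $1$. Let $\|\cdot\|=|\cdot|_\infty+|\cdot|_\theta$ be the Lipschitz norm for the metric $\theta^n$, where $n$ is the length of the common prefix. The normalized transfer operator has a spectral gap, and
\[
L^nv(x)=\sum_{|w|=n}p_w(x)v(wx),\qquad|\log p_w|_\theta\le C,\qquad p_w\ge e^{-CR_w}.
\]
Suppose that $\zeta=O(R)$, $\sup_a|\zeta\circ a|_\theta<\infty$ and $\int\zeta\,d\nu<0$. Analytic perturbation of $L$ shows that for small $\varsigma>0$,
\begin{equation}\label{eq:LD}
|L^ne^{\varsigma\zeta_n}|_\infty\le Ce^{-cn}.
\end{equation}
This gives exponential large deviation bounds for such functions under $\nu$. By Lipschitz approximation, it gives them for continuous observables under $(Z_t,\mu)$.

\section{Stable holonomies at typical points}\label{sec:hol}

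Let $\gamma,\gamma'$ be $u$-curves over the same interval, and let $\Delta=s\circ\gamma'-s\circ\gamma$. For fixed $x$, the points $z_t=Z_t\gamma(x)$ and $z'_t=Z_{t+\Delta(x)}\gamma'(x)$ lie on one stable leaf. Let $w_t,w'_t$ be the images of $\dot\gamma(x),\dot\gamma'(x)$ at these points, and let $P_t,P'_t$ be the oriented planes they span with $G$.

\begin{lemma}\label{lem:Xi}
For every $\eps>0$ there is a Lipschitz function $\Xi<0$ on $M$ such that $\int\Xi\,d\mu<\alpha\chi^s+\eps$ and, with $\cE_t=\exp\int_0^t\Xi(z_u)\,du$,
\[
\dist(z_t,z'_t)^\alpha+\frac{\dist(z_t,z'_t)}{|G(z_t)|}+\dist(P_t,P'_t)\le C\cE_t .
\]
\end{lemma}

\begin{proof}
Fix $t_0$ large and define on $\Lambda$
\[
Q=\max\big\{\|DZ_{t_0}|E^s\|^\alpha,\ \|DZ_{t_0}|E^s\|\,\|(DZ_{t_0}|E^{cu})^{-1}\|\big\}.
\]
Extend $Q$ continuously. After a bounded time, $z_t$ and $z'_t$ are close to each other and to $\Lambda$, and both planes are close to $E^{cu}$. Over a further time $t_0$, the first two terms are multiplied by at most $C_0Q$, with $C_0$ independent of $t_0$. (For the second term, use $G\in P_t$.) The third term becomes at most
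\[
C_0Q\dist(P_t,P'_t)+C(t_0)\dist(z_t,z'_t)^\alpha .
\]
If we give the first term a large weight, the sum is therefore multiplied by at most $2C_0Q$.

Let $\Xi$ be slightly larger than $t_0^{-1}\log(2C_0Q)$ near $\Lambda$. It can be taken negative, by contraction and domination. Iterating, and averaging over the starting time in an interval of length $t_0$, gives the estimate. By Kingman's theorem, $t_0^{-1}\int\log Q\,d\mu\to\alpha\chi^s$.
\end{proof}

\begin{lemma}\label{lem:shear}
Suppose that $\bar f^n$ is continuous on $[x,x']$, and let $T(y)=\tau_n(\gamma(y))$. Then
\[
|\Delta(x)-\Delta(x')|\le C\int_x^{x'}\!\!\int_0^{T+1}\cE_t\psi_t\,dt\,dy+C\sup_{[x,x']}\cE_T .
\]
\end{lemma}

\begin{proof}
Let $T'=\tau_n\circ\gamma'$. Then $\Delta-(T'-T)$ is the flow time from the final section to $z'_T$, which is $O(\cE_T)$. It remains to bound the derivative of $T'-T$.

Let $(e_1,e_2)$ be the positive orthonormal frame of $P_t$ with $e_1=G/|G|$, and let $\sigma_t=\langle w_t,G\rangle/|G|^2$. Both $w_t$ and $G$ solve the variational equation, so
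\[
\dot\sigma_t=\psi_t\,\langle(\nabla G+\nabla G^*)e_2,e_1\rangle .
\]
By Lemma~\ref{lem:Xi}, the frames and the values of $\nabla G$ along the two orbits differ by $O(\cE_t)$. Likewise, the ratio of the two speeds and its inverse are $1+O(\cE_t)$.

Now consider the surfaces swept out by $\gamma$ and $\gamma'$. In flow coordinates, the holonomy between them is $(x,u)\mapsto(x,u+\Delta(x))$, which preserves Lebesgue measure. So by~\eqref{eq:jac}, $|w'_t\wedge G|/|w_t\wedge G|\to1$. The logarithm of this ratio has derivative $O(\cE_t)$, and hence is itself $O(\cE_t)$. Thus $\psi'_t/\psi_t=1+O(\cE_t)$ and $|\dot\sigma_t-\dot\sigma'_t|\le C\cE_t\psi_t$.

Let $\eta$ be the flow time coordinate at the final section. Then
\[
-dT/dy=d\eta(w_T)=\sigma_T+\psi_T|G|\,d\eta(e_2),
\]
and similarly $-dT'/dy=d\eta(w'_T)$. Since $d\eta$ is $C^\alpha$, the difference is at most $C(1+\int_0^T\cE_t\psi_t\,dt+\cE_T\psi_T)$. The boundary terms are absorbed because $\log(\cE_t\psi_t)$ is Lipschitz in $t$.
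\end{proof}

For the rest of this section assume
\begin{equation}\label{eq:bunch}
\chi^u+\alpha\chi^s<0 .
\end{equation}
Choose $\Xi$ with $\chi^u+\int\Xi\,d\mu<0$. Let $\zeta^0$ be $\log|F'|$ plus the induced sum of $\bar\Xi$, so that $\int\zeta^0\,d\nu<0$. Define
\[
\zeta=\zeta^0+c_1+C_1\max\{R-K_1,0\}.
\]
Here $C_1$ is large, $c_1>0$ is small, and then $K_1$ is so large that $\int\zeta\,d\nu<0$. Note that $\zeta\ge R-C$. Set
\[
H(x)=\sup_{j\ge0}\zeta_j(x),\qquad H(w)=\max_{0\le j\le|w|}\sup_{I_w}\zeta_j .
\]
Then $H(w)\le H(x)+C$ for $x\in[w]$.

Follow a $u$-curve over $I_w$ until the time $T$ at which $w$ ends. The letter in position $j\ge0$ contributes at most $C\exp(\zeta^0_j+CR\circ F^j)\le Ce^{\zeta_{j+1}-c_1j}$ to $\int\cE_t\psi_t\,dt$. Hence
\begin{equation}\label{eq:word}
\int_0^{T+1}\cE_t\psi_t\,dt\le Ce^{H(w)},\qquad\cE_T\le Ce^{H(w)}\theta^{|w|}|I_w| .
\end{equation}

\begin{prop}\label{prop:upper}
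For all words $u,w$ and all $u$-curves over $I_{uw}$,
\[
\osc_{I_{uw}}\Delta\le C\theta^{|u|}e^{H(w)}|I_w| .
\]
The same bound holds for $\osc_{I_{auw}}R$, uniformly in $a\in\cA$.
\end{prop}

\begin{proof}
Let $u$ consist of $n\ge|u|$ iterates of $\bar f$. Consider the $k$th iterate from the end. By Lemma~\ref{lem:pass} and~\eqref{eq:good}, it lasts for a time $O(k)$, during which $\psi_t\le C\lambda^{-k}e^{\kappa k}|(\bar f^n)'|$. Also $\cE_t\le Ce^{-c(n-k)}$. So $u$ contributes $O(\theta^n|(\bar f^n)'|)$ to the time integral in Lemma~\ref{lem:shear}. After $u$, apply~\eqref{eq:word}, with an extra factor $O(e^{-cn})$ in $\cE_t$. Integrating over $I_{uw}$ proves the first assertion.

Next, $R_a$ is the sum of the flow time along the branch $a$ and a function $\Delta$. The flow time has derivative at most $C\sum_k\lambda^{-k}e^{\kappa k}\le C$. This proves the second assertion.
\end{proof}

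Define
\[
D(w)=\sup_u\theta^{-|u|}\big(|I_{uw}|+\sup_a\osc_{I_{auw}}R\big).
\]
It follows that
\begin{equation}\label{eq:D}
\begin{gathered}
D(uw)\le\theta^{|u|}D(w),\qquad\osc_{I_w}R_u\le CD(w),\\
|I_w|\le D(w)\le Ce^{H(w)}|I_w| .
\end{gathered}
\end{equation}

\section{Nonintegrability produced by an equilibrium}\label{sec:nonint}

In this section $\Lambda$ is nondegenerate, and we work in a model as in Definition~\ref{def:nd}. Condition~\eqref{eq:bunch} is needed only in Proposition~\ref{prop:UNI}.

\begin{lemma}\label{lem:twin}
There is a germ, say $y_*^+$, reached from two germs in $Y$, by one path containing a singular germ and by another containing none.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cover}(a), one of the germs in Definition~\ref{def:nd} is based in $\bigcup_n\bar f^nY$. So some postsingular germ $\bar f^n\xi$, with $\xi$ singular, is reached from $Y$ without singular germs.

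The germ $\xi$ has infinitely many iterated preimages. Otherwise, by expansion, all preimages of a small one-sided neighborhood of $\xi$ would stay near a finite set, contradicting transitivity. So $\xi$ too is reached from $Y$.
\end{proof}

Let $k_1,k_2:(y_*,y_*+\delta_1]\to Y$ be the inverse branches along the singular and the nonsingular path respectively.

\begin{lemma}\label{lem:grow}
For every sufficiently short interval $B\subset I$ there is an inverse branch $k_B:Y\to B$ with the following properties. Its flow time $T$ is $O(\log(1/|B|))$. Before reaching $Y$, its iterates stay at distance at least $c|B|$ from $\cD$. For every $u$-curve over $k_B(Y)$,
\[
\int_0^{T+1}\cE_t\psi_t\,dt\le C|B|^{c-1}.
\]
\end{lemma}

\begin{proof}
Let $g=\bar f^N$, with $N$ so large that $|g'|\ge8$ and $\cE_t$ decreases by a factor $144$ during each iterate. Lemma~\ref{lem:pass} applies to $g$ and its discontinuity set $\cD_N$. So there is $\delta_0>0$ such that any interval $B_i$ shorter than $\delta_0$ has a quarter $B'_i$, at distance at least $|B_i|/4$ from $\cD_N$, on which $g'$ varies by a factor at most $3$.

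Set $B_0=B$ and $B_{i+1}=gB'_i$, and stop when $|B_i|\ge\delta_0$. Lengths at least double at each step. Along orbits following the intervals $B'_i$,
\[
|(g^i)'|\le12^i|B_i|/|B| .
\]
Hence $\psi_t\le C12^i/|B|$ during step $i$, and $\cE_t\psi_t\le C\min\{e^{Ct},e^{-ct}/|B|\}$. This gives the integral bound. The bound on $T$ follows from area expansion, and the distance bound from expansion of $\bar f$.

It remains to reach $Y$. By Lemma~\ref{lem:cover}(a), some iterate of any interval covers the closure of some $I_w$. So finitely many fixed branches, whose closures avoid $\cD$, suffice to map part of any interval of length $\delta_0$ onto $Y$.
\end{proof}

Fix a word $\mathbf p$. Under~\eqref{eq:bunch}, choose it with $\sup_{I_{\mathbf p}}\zeta_{|\mathbf p|}<0$, which is possible by the ergodic theorem. For a short compact interval $B\subset(y_*,y_*+\delta_1]$ and large $m$, the branches
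\begin{equation}\label{eq:omega}
\omega_i=k_i\circ k_B\circ\mathbf p^m,\qquad i=1,2,
\end{equation}
are good. By Proposition~\ref{prop:ind}(a), they are words.

\begin{prop}\label{prop:pi}
For every $b\ne0$ and every word $u$, there are words $\omega_1,\omega_2$ such that
\[
|e^{ib(R_{u\omega_1}-R_{u\omega_2})}+1|\le\tfrac12\quad\text{on }Y.
\]
For $|b|\ge1$, they can be chosen with $R_{\omega_i}\le C\log(2|b|)$.
\end{prop}

\begin{proof}
Let $\Psi(y)$ be the sum of $\bar\tau$ from $uk_1y$ to $y$, minus the sum from $uk_2y$ to $y$. Uniformly in $u$, the function $\Psi$ is bounded and H\"older on compact subintervals of $(y_*,y_*+\delta_1]$, and tends to $\infty$ at $y_*$. So $|e^{ib\Psi}+1|\le\frac12$ on some interval $B$.

For $|b|\ge1$, we can take $B$ in a fixed compact subinterval, with $|B|\ge c|b|^{-C}$. By Lemma~\ref{lem:grow}, $m=O(\log(2|b|))$ then suffices in~\eqref{eq:omega}. Finally, $R_{u\omega_1}-R_{u\omega_2}=\Psi\circ k_B\circ\mathbf p^m$.
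\end{proof}

\begin{prop}\label{prop:UNI}
Assume~\eqref{eq:bunch} and let $H_*>0$. There are words $\omega_1,\omega_2$ and constants $c_*,C_*>0$ with the following property. For all words $u_1,u_2$, the function $\Psi=R_{u_1\omega_1}-R_{u_2\omega_2}$ satisfies
\[
|\Psi(x)-\Psi(x')|\ge c_*|x-x'|-C_*\theta^{|w|}|I_w|
\]
whenever $H(w)\le H_*$ and $x,x'\in I_w$.
\end{prop}

\begin{proof}
Use~\eqref{eq:omega} with $B=[y_*+\delta,y_*+2\delta]$, and work in the variable $y=k_B\mathbf p^mx$. Let $\gamma_i(y)$ be the point over $y$ reached from $u_ik_iy$, and let $t_i(y)$ be the flow time taken. Then $\Psi=t_1-t_2+\Delta$, where $\Delta=s\circ\gamma_1-s\circ\gamma_2$.

By Lemma~\ref{lem:pass}, each singular step contributes a term $\asymp1/\delta$ to $-dt_1/dy$. The regular steps and the words $u_i$ contribute $O(1)$. Hence
\[
d(t_2-t_1)/dy\ge c/\delta-C .
\]

Now apply Lemma~\ref{lem:shear} to $\Delta$, following the curves to the end of $\mathbf p^mw$. We have $H(\mathbf p^mw)\le H_*+C$ for all $m$. By Lemma~\ref{lem:grow} and~\eqref{eq:word}, the time integral is at most $Ce^{H_*}\delta^{c-1}$, and the remainder is at most $C_*\theta^{|w|}|I_w|$. Choose $\delta$ so small that the term $c/\delta$ dominates, and then fix $m$. Since $|y-y'|\asymp|x-x'|$ for these fixed choices, the result follows.
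\end{proof}

\section{Superpolynomial and exponential mixing}\label{sec:mix}

\begin{thm}\label{thm:rapid}
Let $\Lambda$ be a nondegenerate codimension two singular hyperbolic attractor of a $C^r$ vector field, $r>1$. Let $\mu$ be the SRB measure, or any ergodic equilibrium state of a hyperbolic H\"older potential. If $v,w$ are H\"older and one of them is smooth along the flow, then $\rho_{v,w}(t)=O(t^{-n})$ for every $n$.
\end{thm}

\begin{thm}\label{thm:exp}
Suppose in addition that $\min\{r,2\}>1+\chi^u/|\chi^s|$. Then for every $\eta\in(0,1)$ there are $c,C>0$ such that
\[
|\rho_{v,w}(t)|\le Ce^{-ct}\|v\|_{C^\eta}\|w\|_{C^\eta}\quad\text{for all }v,w\in C^\eta(M),\ t\ge0.
\]
\end{thm}

In this section $s=a+ib$ is a complex parameter, and $L_sv=L(e^{-sR}v)$. For small $|a|$, the family $L_s$ is analytic by Proposition~\ref{prop:ind}(b). It satisfies the standard estimates
\begin{equation}\label{eq:LY}
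\begin{gathered}
|L_{ib}^nv|_\theta\le C(1+|b|)|v|_\infty+\theta^n|v|_\theta,\\
\|L_s^n\|\le(1+|b|)e^{Cn},\qquad\|L_s-L_{ib}\|\le C|a|(1+|b|).
\end{gathered}
\end{equation}
The essential spectral radius of $L_{ib}$ is less than $1$.

\subsection{Reduction to a resolvent estimate}

\begin{lemma}\label{lem:Lap}
Suppose that $1-L_{ib}$ is invertible for all $b\ne0$. Suppose also that for some $A\ge0$ we have $\|(1-L_s)^{-1}\|\le|b|^C$ when $|b|$ is large and $|a|\le c|b|^{-A}$. Then the conclusion of Theorem~\ref{thm:rapid} holds. If $A=0$, so does that of Theorem~\ref{thm:exp}.
\end{lemma}

\begin{proof}
On the suspension of $(F,\nu)$ by $R$, let $V(x,u)$ be $v(Z_{T+u}x)$ minus its mean, and define $W$ similarly from $w$. By Proposition~\ref{prop:ind}(c), their correlation function $\bar\rho$ differs from $\rho_{v,w}$ by $O(e^{-cT})$. Its Laplace transform is
\[
J(s)+\int W_s\,(1-L_s)^{-1}L_sV_s\,d\nu ,
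\]
where $V_s=\int_0^Re^{su}V\,du$ and $W_s=\int_0^Re^{-su}W\,du$. The term $J$ accounts for orbits making no return, and is bounded and analytic for small $|a|$.

On each $I_a$, the function $V$ is $\eta'$-H\"older with constant $Ce^{C\eta'(T+R)}$, for every small $\eta'$. Taking $\eta'$ small and $\theta$ close to $1$, we get $\|L_sV_s\|\le C(1+|b|)e^{CT}$. The simple pole at $s=0$ is removable because $V$ has mean zero.

Let $\varphi\in C_c^\infty(-1,1)$ have integral $1$ and vanishing moments of orders $1,\dots,k$. Set $\varphi_B(t)=B\varphi(Bt)$. Then $\rho_{v,w}-\rho_{v,w}*\varphi_B$ is $O(B^{-\eta})$ for $C^\eta$ observables, and $O(B^{-k})$ if one of them is smooth along the flow. In the inversion formula for $\bar\rho*\varphi_B$, move the contour to $a=-c(1+|b|)^{-A}$. For every $m$ this gives
\[
|\bar\rho*\varphi_B(t)|\le C_me^{CT}B^m\int_\R(1+|b|)^{C-m}e^{-ct(1+|b|)^{-A}}\,db .
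\]
If $A=0$, fix $m$ large and take $B=e^{\eps t}$, $T=\eps t$ with $\eps$ small. If $A>0$, take $B=t^{1/(2A)}$ and $T=k\log t$, with $k$ large and then $m$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rapid}}

Let $|b|$ be large. Suppose that $\|(1-L_{ib})v\|\le|b|^{-A}\|v\|$ for some $v$ with $|v|_\infty=1$, where $A$ is large. By~\eqref{eq:LY}, $|v|_\theta\le C|b|$. So $|v-L_{ib}^nv|_\infty\le n\eps$, where $\eps=C|b|^{1-A}$. Choose $x$ with $|v(x)|\ge1-\eps$. Expanding the square gives
\[
\sum_{|w|=n}p_w(x)\,\big|e^{-ibR_w(x)}v(wx)-v(x)\big|^2\le Cn\eps .
\]

Let $u$ be a power of $\mathbf p$, of length $O(\log|b|)$, such that $\osc_{[u]}v\le\frac1{10}$. The two words $w=u\omega_i$ of Proposition~\ref{prop:pi} have length $O(\log|b|)$ and satisfy $p_w\ge|b|^{-C}$. If $A$ is large enough, both numbers $e^{-ibR_w(x)}v(wx)$ are therefore within $\frac1{10}$ of $v(x)$. But the two values of $v(wx)$ are nearly equal and the two phases are nearly opposite. This is a contradiction.

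As $1-L_{ib}$ is Fredholm of index zero, $\|(1-L_{ib})^{-1}\|\le|b|^A$. The same argument with $\eps\to0$ excludes the eigenvalue $1$ for each $b\ne0$. By~\eqref{eq:LY}, a polynomial resolvent bound persists for $|a|\le c|b|^{-A-1}$. Now apply Lemma~\ref{lem:Lap}.\qed

\subsection{Proof of Theorem~\ref{thm:exp}}

The hypothesis is~\eqref{eq:bunch}. We show that for some $N$ and all large $|b|$,
\begin{equation}\label{eq:L2}
\int|L_{ib}^{Nn}v|^2\,d\nu\le Ce^{-cn}\|v\|^2\quad\text{for }n\ge\log|b| .
\end{equation}

\emph{Step 1: good futures are frequent.} Let $V=e^{\varsigma H}$. Then $V\le\sum_{j<N}e^{\varsigma\zeta_j}+e^{\varsigma\zeta_N}V\circ F^N$. By~\eqref{eq:LD}, $V$ is integrable and $L^NV\le C_2+V/4$ for all large $N$, with $C_2\ge1$ independent of $N$.

Let $\chi_0=1/(4C_2)$ on $\{V\le4C_2\}$ and $\chi_0=1$ elsewhere. Then $\chi_0L^NV\le V/2$, so
\[
\int\prod_{k=1}^n\chi_0\circ F^{Nk}\,d\nu\le C2^{-n}.
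\]
Outside a set of measure $O(e^{-cn})$, there are thus at least $c_2n$ indices $k\le n$ for which every prefix $w$ of $F^{Nk}x$ has $H(w)\le H_*$. The constant $H_*$ does not depend on $N$.

Apply Proposition~\ref{prop:UNI} with this $H_*$. Add prefixes to $\omega_1,\omega_2$ so that both have length $N$. Fix words $a_1,a_2$ of equal length whose intervals have disjoint closures. We will choose, in this order, $Q$ and $N$ large, $\eps_0$ small, $K_2$ large, and $\eta$ small.

A \emph{stopping word} is a minimal word $w$ with $|b||I_w|\le\eps_0$. It is \emph{admissible} if $H(w)\le H_*$ and $R\le K_2$ on its last letter. In that case $|b||I_w|\ge\eps_1$, where $\eps_1=\eps_0e^{-CK_2}$. Also $|w|\ge c\log|b|$, because $\zeta\ge R-C$. Set $\md(w)=|b|D(w)+\theta^{|w|}$. By~\eqref{eq:D}, $\md(uw)\le\theta^{|u|}\md(w)$, and for large $|b|$,
\begin{equation}\label{eq:adm}
\md(w)\le Ce^{H_*}|b||I_w|\quad\text{for admissible }w.
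\end{equation}

\emph{Step 2: cancellation.} Say that $U>0$ \emph{dominates} $v$ if $|v|\le U$ and, whenever $\md(w)\le1$,
\[
\osc_{[w]}\log U\le Q\md(w),\qquad\osc_{[w]}v\le Q\md(w)\inf_{[w]}U .
\]
By~\eqref{eq:D}, the pair $(L_{ib}^Nv,L^NU)$ then satisfies both inequalities with $C(1+Q\theta^N)$ in place of $Q$. We arrange that this is at most $Q/4$.

Let $w$ be admissible. Denote by $A_j$ the term of $L_{ib}^Nv$ belonging to $\omega_j$, and by $B_j$ the corresponding term of $L^NU$. We claim that for some $i,j\in\{1,2\}$,
\begin{equation}\label{eq:cancel}
|A_1+A_2|\le B_1+B_2-\eta B_j\quad\text{on }[wa_i].
\end{equation}
If $|v|\le U/2$ somewhere on $[\omega_jw]$, then $|v|\le3U/4$ throughout that cylinder, and the claim follows.

Otherwise, each $\arg v(\omega_jx)$ varies by at most $CQ\theta^N\md(w)$ on $[w]$. Let $x\in[wa_1]$ and $x'\in[wa_2]$, so that $|x-x'|\ge c|I_w|$. By Proposition~\ref{prop:UNI} and~\eqref{eq:adm}, if $N$ and $|b|$ are large then $\arg(A_1/A_2)$ changes by at least $c|b||I_w|\ge c\eps_1$ between $x$ and $x'$. It changes by at most $C\md(w)$, which is less than $1$ if $\eps_0$ is small. So on one of the two cylinders this argument stays at distance at least $c\eps_1/2$ from $2\pi\Z$. There,
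\[
|A_1+A_2|\le B_1+B_2-c\eps_1^2\min\{B_1,B_2\}.
\]
Since $B_1/B_2$ varies by a factor at most $2$ on $[w]$, this proves~\eqref{eq:cancel}.

Let $\chi=1-\eta$ on the selected cylinders $[\omega_jwa_i]$, and $\chi=1$ elsewhere. A function $\chi\circ u$ with $|u|=N$ is nonconstant on $[w']$ only if $w'$ is a prefix of a selected $wa_i$. In that case $\md(w')\ge c\eps_1$. So for small $\eta$, the function $L^N(\chi U)$ dominates $L_{ib}^Nv$. Let $E$ be the union of the selected $[wa_i]$. By Cauchy--Schwarz,
\[
(L^N(\chi U))^2\le(1-\eta'1_E)L^N(U^2),
\]
with $\eta'>0$ independent of $b$. Starting from $U=\|v\|$, we obtain sets $E_1,E_2,\dots$ such that
\begin{equation}\label{eq:prod}
\int|L_{ib}^{Nn}v|^2\,d\nu\le\|v\|^2\int\prod_{k=1}^n(1-\eta'1_{E_k}\circ F^{Nk})\,d\nu .
\end{equation}

\emph{Step 3: cancellations are frequent.} Let $T_k$ be the position at which the stopping word of $F^{Nk}x$ ends. These are nondecreasing stopping times, and $T_k\le Nk+C\log|b|$. By uniform expansion, a letter $a$ in a given position ends at most $C\sup_{I_a}R$ of these words. So the number of $k\le n$ whose last letter violates $R\le K_2$ is at most
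\[
C\sum_{j\le Nn+C\log|b|}(R\,1_{\{R>K_2-C\}})\circ F^j .
\]
Take $K_2$ large and $n\ge\log|b|$. By~\eqref{eq:LD}, this number is less than $c_2n/2$ outside an exponentially small set. With Step~1, at least $c_2n/2$ of the stopping words are then admissible.

At most $CK_2$ admissible words end at any one position. Going through $k$ in order, retain an admissible word if it ends more than $|a_1|$ places after the last retained one. This rule is adapted to the stopping times, and it retains at least $c_3n$ words. Given the letters up to a retained $T_k$, the continuation $a_i$ required by $E_k$ has conditional probability at least $p_0>0$, by the Gibbs property. Successive conditioning bounds the right-hand integral in~\eqref{eq:prod} by $C(1-\eta'p_0)^{c_3n}+Ce^{-cn}$. This proves~\eqref{eq:L2}.

\emph{Step 4: the resolvent.} The spectral gap gives $|L_{ib}^mv|_\infty\le\int|v|\,d\nu+Ce^{-cm}\|v\|$. Together with~\eqref{eq:LY} and~\eqref{eq:L2}, this yields $\|L_{ib}^n\|\le|b|^Ce^{-cn}$ for all $n$.

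On a small disk centered at $ib$, the subharmonic function $\log\|L_s^n\|$ is therefore at most $C\log|b|+Cn$, and at most $C\log|b|-cn$ on the vertical diameter. By the two constants theorem, $\|L_s^n\|\le|b|^Ce^{-cn/2}$ for $|a|\le c'$, with $c'$ independent of $b$. Lemma~\ref{lem:Lap} now applies with $A=0$.\qed

\section{Optimality}\label{sec:opt}

For $h$ small in $C^1$, let $Z^h_t$ be the flow of $G/(1+h)$, and let $\mu^h$ be the normalization of $(1+h)\mu$. The set $\Lambda$ remains a singular hyperbolic attractor, with the same sections and quotient map. The measure $\mu^h$ is an equilibrium state of the hyperbolic potential $\phi/(1+h)$, and it is SRB if $\mu$ is. The ratio $\chi^u/\chi^s$ is unchanged.

Fix a continuous function $\varpi>0$ with $\varpi(t)=O(t^{-n})$ for all $n$, such as $e^{-\sqrt t}$. Say that the \emph{rate $\varpi$ fails} if $\rho_{v,w}\ne O(\varpi)$ for some $v,w\in C^\infty(M)$, and also for some Lipschitz $v,w$ that are smooth along the flow.

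\begin{thm}\label{thm:slow}
Let $\dim M=3$, let $G$ be $C^2$, and let $\mu$ be as in Section~\ref{sec:ind}. Suppose that $1<r<r_*<2$, where $r_*=1+\chi^u/|\chi^s|$. Then the rate $\varpi$ fails for $(Z^h_t,\mu^h)$, for a residual set of small $h$ in the $C^r$ closure of $C^\infty(M)$.
\end{thm}

\begin{thm}\label{thm:Ck}
For every integer $k\ge2$, there is a $C^k$ vector field with a nondegenerate codimension two singular hyperbolic attractor for whose SRB measure the rate $\varpi$ fails.
\end{thm}

\begin{cor}\label{cor:sharp}
Let $\mu$ be the SRB measure of a nondegenerate singular hyperbolic attractor of a three-dimensional $C^2$ vector field. Then $1<r_*<2$, and the following hold.

(a) If $r>r_*$, every small $C^r$ time change mixes exponentially.

(b) If $1<r<r_*$, every small $C^r$ time change mixes superpolynomially, but the rate $\varpi$ fails generically in the sense of Theorem~\ref{thm:slow}.
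\end{cor}

\begin{proof}
By Theorems~\ref{thm:rapid}, \ref{thm:exp} and~\ref{thm:slow}, it suffices to prove $\chi^u<|\chi^s|$. Ruelle's inequality for the reversed flow gives $\chi^u=h(\mu)\le|\chi^s|$. In case of equality, $\mu$ has positive densities on stable leaves~\cite{LY}. Its support, which is $\Lambda$~\cite{APPV}, is then saturated by stable leaves. So $\Lambda$ contains the strong stable manifold of an equilibrium, where $G\in E^s$. This is impossible because $G\in E^{cu}$ on $\Lambda$.
\end{proof}

\subsection{Approximate eigenfunctions}

We use an elementary fact about smoothing. Suppose that a bounded function varies by at most $\eps$ between points of a set $\Omega$ at distance at most $\delta$. Then a partition of unity at scale $\delta$ gives a smooth function, with the same bound, that is within $\eps$ of it on $\Omega$ and has $C^r$ norm $O(\delta^{-r})$.

\begin{lemma}\label{lem:Baire}
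Let $\cH$ be a small ball in a closed subspace of $C^r(M)$. Suppose that for a dense set of $h_0\in\cH$ there are $c,C>0$, elements $h_b\to h_0$ as $b\to\infty$, and measurable functions $\Theta=\Theta_b$, such that for large $b$:

(i) $\int|e^{i\Theta}\circ Z^{h_b}_t-e^{ibt}e^{i\Theta}|\,d\mu^{h_b}\le b^{-c}t$ for all $t\ge1$;

(ii) on a set of measure $1-o(1)$, the function $e^{i\Theta}$ varies by $o(1)$ between points at distance at most $b^{-C}$.

\noindent Then the rate $\varpi$ fails for a residual set of $h\in\cH$.
\end{lemma}

\begin{proof}
Let $\cH_n$ be the closed set of $h$ for which
\[
|\rho_{v,w}(t)|\le n\varpi(t)^{1/n}\|v\|_{\Lip}\|w\|_{\Lip}\quad\text{for all $v,w$ and $t\ge1$.}
\]
If the rate does not fail, then by the Banach--Steinhaus theorem it holds with a bound involving finitely many derivatives of $v$ and $w$. Mollification then shows that $h\in\bigcup_n\cH_n$.

By (ii), $e^{i\Theta}$ is within $o(1)$ in $L^1$ of a function $W$ with $|W|\le1$ and $\|W\|_{\Lip}=O(b^C)$. Choose $t\asymp b^{c/2}$ with $e^{ibt}=-1$. By (i), the flow $Z^{h_b}$ has $\operatorname{Re}\rho_{\overline W,W}(t)\le-1+o(1)$. Since $\varpi(t)^{1/n}b^{2C}\to0$, we get $h_b\notin\cH_n$ for large $b$. So each $\cH_n$ is nowhere dense.
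\end{proof}

\subsection{Proof of Theorem~\ref{thm:slow}}

We verify the hypotheses of Lemma~\ref{lem:Baire} for smooth $h_0$. Replacing $G$ by $G/(1+h_0)$, we may take $h_0=0$. Note that~\eqref{eq:bunch} holds with $\alpha=1$.

Fix $r'\in(r,r_*)$ and $\eps>0$ with $c_0=(1-\eps)r_*/r'-1>0$. Put
\[
\ell=\log b,\qquad\delta=b^{-1/r'},\qquad T_-=\frac{(1-\eps)\ell}{r'|\chi^s|},\qquad T_+=\frac{(1-\eps)\ell}{r'\chi^u}.
\]
Then $e^{-\chi^u(T_-+T_+)}=b^{-1-c_0}$. Let $\eps'$ be much smaller than $\eps$ and $c_0$. In exponents of the form $C\eps'$, the constant $C$ does not depend on $\eps'$.

Choose a small disk $\Sigma\subset\pi^{-1}Y$ of positive transverse measure. Almost every radius has the property that the $u$-neighborhood of $\partial\Sigma$ has transverse measure $O(u)$, and we take such a radius. List the \emph{hits} of $\Sigma$ by the orbit of $z$ as $y_i=Z_{t_i}z$, and define
\[
t^+(y_i)=t_{i+1}+s(y_{i+1})-t_i-s(y_i).
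\]
Thus $Z_{t^+(y_i)}\pi y_i\sim\pi y_{i+1}$. A lift of $z$ to the suspension in Proposition~\ref{prop:ind}(c) determines a sequence of returns to $\pi^{-1}Y$, which we call \emph{marks}.

\emph{Step 1: typical orbits.} There is a set $\Omega$ of measure $1-O(b^{-c})$ whose points have a lift with the following properties on the time window $[-T_--2,T_+]$.
\begin{itemize}
\item[(1)] The orbit of any point within $\delta$ of $z$ stays within $b^{-\eps/(2r')}$ of the orbit of $z$.
\item[(2)] Every subinterval of length $\eps'\ell$ contains a hit and a mark. Crossings of $X$ are at distance at least $b^{-\eps'}$ from $\partial\Sigma$. Marks project at distance at least $b^{-\eps'}$ from $\partial Y$.
\item[(3)] The word $w$ between marks at times $t<t'$ satisfies $H(w)\le\eps'\ell$ and $|I_w|\le b^{\eps'}e^{-\chi^u(t'-t)}$.
\end{itemize}
For (1), apply large deviations to $\log\|DZ_{\pm t_0}\|$ with $t_0$ large. Here we use $\dim M=3$, so that the top exponent of the reversed flow is $|\chi^s|$. The gaps between hits and the bound on $|I_w|$ are also large deviation estimates. The functions $R$ and $H$ have exponential tails. Lastly, the $u$-neighborhood of $\partial Y$ has $\nu$-measure $O(u^c)$. Indeed, outside a set of such measure, cylinders of depth $c\log(1/u)$ are longer than $u$, and only boundedly many of those meet the neighborhood. A union bound over the window completes the verification.

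\emph{Step 2: the present position determines an earlier return time.} Let $z,z'\in\Omega$ be within $\delta$ of each other. By (1) and (2) their hits correspond, with times differing by $O(b^{-c})$. We claim that
\begin{equation}\label{eq:det}
|t^+(y_i)-t^+(y'_i)|\le b^{-1-c_0/2}\quad\text{if }|t_i+T_-|\le\tfrac32 .
\end{equation}

By (2), a mark followed by the letter $a$ projects at distance at least $b^{-C\eps'}$ from $\partial I_a$. So by (1), the orbit of $z'$ follows the same letters as that of $z$. Take the first mark occurring at least a large fixed time after $t_{i+1}$. Let $w$ be the word from this mark to the last mark in the window. Then the two orbits cross the section at this mark over points $x,x'\in I_w$. By (3), $|I_w|\le b^{-1-c_0+C\eps'}$.

Flow arcs of $\bar X$ around $\pi y_i$ and $\pi y_{i+1}$ forward to this crossing. This takes time $O(\eps'\ell)$. We obtain two $u$-curves over an interval of radius at least $b^{-C\eps'}$ about $x$, and this interval contains $I_w$. The two flow times have derivatives $O(b^{C\eps'})$. As a function of $x$, the quantity $t^+(y_i)$ is the difference of these flow times plus the function $\Delta$ of the two curves. By Proposition~\ref{prop:upper} and (3), its oscillation on $I_w$ is $O(b^{C\eps'}|I_w|)$. This proves~\eqref{eq:det}.

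\emph{Step 3: the delayed correction.} Let $E(y)$ be the representative of $bt^+(y)$ modulo $2\pi$ in $[E_0,E_0+2\pi)$. By averaging over $E_0\in[0,2\pi]$, we can arrange that $E$ is within $b^{-c_0/4}$ of an endpoint only on a set of transverse measure $O(b^{-c_0/4})$. Remove from $\Omega$ the points having such a hit in the window.

Let $\varphi\in C_c^\infty(-1,1)$ have integral $1$, and let $\Phi(u)=\int_{-\infty}^u\varphi$. Define
\begin{align*}
g(z)&=\sum_iE(y_i)\,\varphi(t_i+T_-),\\
\Theta(z)&=-b\,(t_j+s(y_j))+\sum_{i<j}E(y_i)\,\Phi(t_i+T_-),
\end{align*}
where $j$ is any index with $t_j\ge0$. Modulo $2\pi$, the value $\Theta(z)$ does not depend on $j$. Along the flow, $\Theta$ has derivative $b-g$.

The function $g$ is bounded. By~\eqref{eq:det}, it varies by $O(b^{-c})$ between points of $\Omega$ at distance at most $\delta$. So there is a smooth $\tilde g$ with $\int|g-\tilde g|\,d\mu=O(b^{-c})$ and $\|\tilde g\|_{C^r}=O(b^{r/r'})$. Set $h_b=-\tilde g/b$, which tends to $0$ in $C^r$.

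Along $Z^{h_b}_t$, the derivative of $\Theta$ is $b+(\tilde g-g)/(1+h_b)$. This gives (i). For (ii), note that $\Theta$ involves $O(\ell)$ hits, all within time $O(\ell)$, and that $s$ is H\"older. So on $\Omega$ each term varies by at most $b^{-1}$ over distances $b^{-C}$, if $C$ is large.\qed

\subsection{Proof of Theorem~\ref{thm:Ck}}

We use many weakly contracting directions to record a long stretch of the past.

\emph{The attractor.} Let $\bar f(x)=\sgn(x)(1.9|x|^{0.9}-1)$. Since $\bar f'>\sqrt2$ on $[-1,1]$, this map is locally eventually onto~\cite{Wi}. Its absolutely continuous invariant measure $\bar\mu$ has bounded density. Choose $\lambda(x)\in(0,1]$, smooth for $x\ne0$ and proportional to $|x|$ near $0$, with $-\int\log\lambda\,d\bar\mu<1/(100k)$. Let $m=300k$ and $\vartheta=3^{-1/m}$. For $y\in[-1,1]^m$, define
\begin{gather*}
f(x,y)=\big(\bar fx,\ \lambda(x)Ay+\tfrac12\sgn(x)e_1\big),\\
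Ay=(\pm y_m/3,\vartheta y_1,\dots,\vartheta y_{m-1}),
\end{gather*}
with the sign chosen so that $\det A>0$. The map $f$ is injective, and its second component lies in a compact cube $Q\subset(-1,1)^m$.

Apply the geometric Lorenz construction to the linear field $(x,-y,-0.9z)$. The return maps from the exit faces are smooth because $\lambda(x)/|x|$ is constant near $0$. This realizes $f$ as the Poincar\'e map of a $C^\infty$ flow, with return time $\tau=\text{const}-\log|x|$. The $y$-directions form the stable bundle. Domination and area expansion hold for every ergodic measure, and hence uniformly. The attractor is thus singular hyperbolic of codimension two. It is nondegenerate because $\bar f$ is locally eventually onto.

\emph{The time changes.} For $J\in\cZ_n$, let $K_J=f^n(J\times Q)$. This is a union of uniformly Lipschitz graphs over $\bar f^nJ$. Consider the smooth compactly supported functions on the section that, for some $n$, depend only on $x$ on each $K_J$ with $J\in\cZ_n$. They form a vector space. Multiplying by a fixed bump function in the flow direction turns such a function $h$ into a time change with roof $\tau+h$. Let $\cH$ be a small ball in the $C^k$ closure of this space. Fix $h_0$ in the space itself, with associated integer $n_0$.

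Put $n=\lceil6\log b\rceil$ and $\delta=b^{-1/(2k)}$. For $x\in\bar f^nJ$, let $x_{-j}$ denote its preimages along the branch. Let $J^*$ be the set of $x$ whose $10\delta$-neighborhood lies in $\bar f^nJ$ and satisfies, throughout,
\[
\min_{1\le j\le n}|x_{-j}|\ge\delta,\qquad\prod_{j=1}^n\lambda(x_{-j})\ge\delta^{1/4}.
\]
This holds if $x$ itself satisfies the two inequalities with $\delta^{1/2}$ and $\delta^{1/8}$. By boundedness of the density and large deviations, the parts of the sets $K_J$ over $J^*$ have total measure $1-O(b^{-c})$.

Within $10\delta$ of $J^*$, the map $f^n$ contracts fibers by no more than a factor $c\,9^{-n/m}\delta^{1/4}\ge c\delta^{3/8}$. By injectivity, $K_J$ is there at fiber distance at least $c\delta^{3/8}$ from every other $K_{J'}$. Take a cutoff in $x$ that equals $1$ on $J^*$ and is supported within $\delta$ of $J^*$. Multiply it by a cutoff at scale $\delta$ that equals $1$ on the part of $K_J$ over this support. The resulting functions $\chi_J$ belong to our vector space, have disjoint supports, and have $C^k$ norm $O(\delta^{-k})$.

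On the part of $K_J$ over $J^*$, the coordinate $x_{n_0-n}$ varies by $O(b^{-2})$. So $b(\tau+h_0)\circ f^{n_0-n}$ is within $O(b^{-1/2})$ of a constant $E_J\in[0,2\pi)$ there, modulo $2\pi$. Define
\[
h_b=h_0-\frac1b\sum_JE_J\chi_J,\qquad\Theta=b\sum_{j=1}^{n-n_0}(\tau+h_0)\circ f^{-j}.
\]
Then $\|h_b-h_0\|_{C^k}=O(b^{-1/2})$. Outside a set of measure $O(b^{-c})$,
\[
\Theta\circ f-\Theta=b(\tau+h_b)+O(b^{-1/2})\pmod{2\pi}.
\]
Extend $\Theta$ so that it increases at rate $b$ along $Z^{h_b}_t$ between returns. This gives (i) in Lemma~\ref{lem:Baire}.

For (ii), discard also the points within time $1/b$ of the section and those whose last return has $|x|<\delta$. Remaining points at distance at most $b^{-C}$ have their last returns in the same $K_J$, where $\Theta$ has polynomially bounded Lipschitz constant. So (ii) holds, and Lemma~\ref{lem:Baire} completes the proof.\qed

\end{document}
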